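\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\GL}{\mathrm{GL}_2^+(\R)}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the growth exponents of billiards in typical polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $A$, the billiard in a Baire typical polygon with sufficiently many sides has more than $T^A$ generalized diagonals of length at most $T$, for arbitrarily large $T$. Hence no single degree bounds the complexity of polygonal billiards, even among typical convex tables, and a typical polygon with many sides has no growth exponent. The proof constructs a self-similar system of piecewise translations that refocuses many rays in a short time, and finds it near every polygon by renormalization.
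\end{abstract}
\maketitle

\section{Introduction}

A basic question about a dynamical system of zero entropy is how fast its orbits multiply. Let $\cP_N\subset\R^{2N}$ be the open set of simple $N$-gons. A \emph{generalized diagonal} of $P\in\cP_N$ is a billiard trajectory that joins two vertices and meets no vertex in between. We write $\cN_P(T)$ for the number of those of length at most $T$. The \emph{complexity} $\mathrm p_P(n)$ is the number of sequences of $n$ sides that a trajectory can hit consecutively.

In \cite{Ka1} Katok proved that both functions grow subexponentially. For rational polygons $\cN_P$ grows quadratically, by Masur \cite{Ma1,Ma2}, and $\mathrm p_P$ grows cubically, see \cite{CHT}. Katok \cite{Ka2} conjectured that $\cN_P(T)=O(T^{2+\epsilon})$ for all polygons, and Gutkin's survey \cite{Gu} records the weaker conjecture that the complexity is bounded by a polynomial of some degree $d$. Hooper \cite{Ho} gave lower bounds of order $T\log^kT$ on open sets of polygons.

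The results on typical behaviour have supported these conjectures. Boshernitzan obtained the bound $T^{2+\epsilon}$ for trajectories between almost every pair of points, see \cite{GR}. Scheglov \cite{Sc} proved $\cN_P(T)=O(\exp T^\epsilon)$ for almost every triangle. The work closest to this paper is that of Krueger, Nogueira and Troubetzkoy \cite[Theorem 1]{KNT}. They show that for a residual set of $P\in\cP_N$,
\begin{equation}\label{knt}
\frac{\log\cN_P(n)}{\log n}\to2
\quad\text{and}\quad
\frac{\log\mathrm p_P(n)}{\log n}\to3
\quad\text{along a subsequence,}
\end{equation}
and they leave open whether the subsequence can be removed.

We show that it cannot, and that no other fixed exponent gives an upper bound.

\begin{main}\label{thmA}
For every $A>0$ there is $N_0$ such that, for every $N\ge N_0$, a residual set of $P\in\cP_N$ satisfies
$$\limsup_{T\to\infty}\frac{\cN_P(T)}{T^A}=\infty .$$
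\end{main}

Convex polygons form an open subset of $\cP_N$, so the theorem also holds for typical convex polygons. For large $N$ the polygons that obey Katok's bound form a meagre set. Our next theorem shows that no degree $d$ in the weaker conjecture can serve all polygons, and that growth exponents typically do not exist.

\begin{main}\label{thmB}
For every $A>3$ and every sufficiently large $N$, a residual set of $P\in\cP_N$ satisfies
$$\liminf_{T\to\infty}\frac{\log\cN_P(T)}{\log T}\le2,\qquad
\limsup_{T\to\infty}\frac{\log\cN_P(T)}{\log T}\ge A,$$
$$\liminf_{n\to\infty}\frac{\log\mathrm p_P(n)}{\log n}\le3,\qquad
\limsup_{n\to\infty}\frac{\log\mathrm p_P(n)}{\log n}\ge A .$$
\end{main}

We make no claim about polygons with few sides, about Lebesgue typical polygons, or about upper bounds whose degree depends on the polygon.

Both theorems rest on a universality property. A \emph{network} is a finite graph that models narrow beams of trajectories, which are split and merged at vertices called \emph{gates}. A \emph{free copy} of it in a polygon is a system of generalized diagonals with this pattern whose lengths, displacements and directions can all be varied independently by perturbing the polygon. The precise definitions are in Sections \ref{lenses} and \ref{rings}.

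\begin{main}\label{thmC}
For every network $G$ whose nodes are all gates there is $N_0$ such that, for $N\ge N_0$, the polygons carrying a free copy of $G$ are dense in $\cP_N$.
\end{main}

Our use of self-similarity echoes an idea of Peres and Rodrigues \cite{PR}. They collapse the long excursions of a translated cone exchange into a return map to a cone, whose translations are proportional to the scale, so that one feature of the dynamics is repeated along a geometric sequence of scales. In the plane of positions and slopes of a beam, a translation of a cone by an amount proportional to the height acts as a lens. We build such lenses and repeat them at the scales $\rho,\rho^2,\dots$. No theorem of \cite{PR} is needed.

Several ideas are borrowed from other work. The recursive use of lenses resembles the lower bound for parametric shortest paths in \cite{MS}. Computation by light rays goes back to \cite{RTY}, and we use Bennett's method \cite{Be} of making it reversible. Deducing generic fast growth from a dense set of degenerate systems is the strategy of Kaloshin \cite{Kal}. Lemma \ref{dense} follows a method of Mirzakhani and Wright \cite{MW}.

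The plan of the paper is the following. In Section \ref{lenses} we construct efficient lenses, and in Section \ref{fixed} we reproduce their iterates inside one fixed network. In Section \ref{renorm} we renormalize families of rational polygons. In Section \ref{rings} we find networks on the limiting surfaces. Sections \ref{proofC} and \ref{proofAB} contain the proofs of the main theorems.

\section{Networks and lenses}\label{lenses}

In this section we introduce a linear model for narrow beams, and we construct in it lenses that refocus many rays quickly.

A \emph{gate} is a node with two entries, numbered $1,2$, and three exits, numbered $0,1,2$. Each of these ports carries at most one edge. A \emph{network} is a finite directed graph with edge lengths $L_e>0$ and no isolated nodes. Each node is a gate, a plain node (one incoming and one outgoing edge), an input (one outgoing edge) or an output (one incoming edge). Edges have length $1$ unless we say otherwise.

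A \emph{setting} assigns a vector $(a_e,b_e)\in\R^2$ to each edge. A \emph{run} is a directed path with a \emph{state} $(x,u)$ at each of its nodes. We call $x$ the position and $u$ the slope. Along an edge $e$ the state changes by
\begin{equation}\label{edge}
(x,u)\longmapsto(x+L_eu+a_e,\ u+b_e).
\end{equation}
A run that passes through a gate from entry $k$ must have $x\ne0$ there. It leaves by exit $k$ if $x>0$ and by exit $k-1$ if $x<0$. The \emph{duration} of a run is the length of its path.

A gate that uses only entry $2$ and exits $1,2$ is a \emph{fork}; it has a negative and a positive exit. A gate that uses only entries $1,2$ and exit $1$ is a \emph{join}; it has a positive and a negative entry. We use three simple facts throughout.
\begin{enumerate}
\item The threshold $0$ of a gate may be replaced by any number, by changing $a_e$ on the adjacent edges.
\item Along a given path the states depend linearly on the initial state and the setting. Small changes of these preserve the sign conditions, and a change $(x,u)$ of the initial state travels \emph{freely}, becoming $(x+tu,u)$ at time $t$. Lengths and positions may also be multiplied by a common positive factor.
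\item A network whose gates are forks and joins can be reversed. One reverses the arrows, exchanges forks with joins and positive ports with negative ones, and replaces each state $(x,u)$ by $(-x,u)$. The new edge maps again have the form \eqref{edge}.
\end{enumerate}

A \emph{lens of depth $d\ge0$ and duration $\Lambda$} consists of a network with unit edges, a setting, and a finite set $F$ of positive numbers, its \emph{slopes}. Its inputs and its outputs are numbered $1,\dots,W$. For all $w$, all $f\in F$ and all $t\in\{0,\dots,d\}$ we require a run of duration $\Lambda$
$$\text{from }(tf,f)\text{ at input }w\quad\text{to }((t-d)f,f)\text{ at output }w .$$
The lens has \emph{cost} $Z$ if it has at most $ZW$ edges. A single edge is a lens of any depth with one slope.

The next lemma multiplies the number of slopes by $n$, while $n$ enters the duration and the cost only additively or through a logarithm.

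\begin{lemma}\label{step}
Let $m\ge1$ and $n\ge2$ be powers of two. Suppose there is a lens of depth $3n-1$ with $m$ slopes, duration $\Lambda$ and cost $Z$. Then for every $d$ there is a lens of depth $d$ with $mn$ slopes, duration at most $2\log_2(mn)(\Lambda+3n)$ and cost $3Z+20n$.
\end{lemma}

\begin{proof}
Let the given lens have $W$ inputs and slopes $g_1,\dots,g_m$. Put
$$M=mn,\quad \Lambda'=\Lambda+3n-1,\quad t_0=\log_2m+2,\quad
\Theta=2t_0+(2\log_2M-1)\Lambda' .$$
The new lens will have duration $\Theta$ and slopes $f_j=(\Theta+d+1)^j$, $1\le j\le M$.

\emph{The router.} Connect the $M$ leaves of a complete binary tree of forks to those of a complete binary tree of joins. Give length $\Lambda'$ to the \emph{inner} edges, that is, those between two gates. A ray that starts from $(tf_j,f_j)$ at time $0$ is to reach the first gate at time $t_0$ and use the $j$-th leaf edge, where we add $(-(\Theta+d)f_j,0)$. Its position at time $s$ is then $(t+s)f_j$ in the first tree and $(t+s-\Theta-d)f_j$ in the second. At each gate the absolute value of this position lies in $[f_j,(\Theta+d)f_j]$. These intervals are disjoint, so thresholds can be chosen that enforce these paths. At time $\Theta$ the state is $((t-d)f_j,f_j)$.

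\emph{Trains.} Take $nW$ copies of the router. We modify them so that a large slope can be added to each ray. Divide the inner edges into ordered $n$-tuples, called \emph{trains}. The number of trains is a multiple of $W$, so we can assign the trains bijectively to the input--output pairs of disjoint copies of the given lens.

Delete the inner edges. At each gate attach a join in front of both entries and a fork behind all three exits, by unit edges. If the deleted edge $e$ started at exit $k$ of a gate, then $k\ne0$. Let $F(e)$ be the fork at that exit and $J'(e)$ the join at entry $k$ of the same gate. If $e$ ended at entry $k$ of a gate, let $J(e)$ be the join at that entry and $F'(e)$ the fork at exit $k-1$ of the same gate. For each train $(e_1,\dots,e_n)$ and each $p<n$, add unit edges
\begin{itemize}
\item from the positive exit of $F(e_p)$ to the positive entry of $J'(e_{p+1})$;
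\item from the negative exit of $F'(e_p)$ to the negative entry of $J(e_{p+1})$.
\end{itemize}
Identify the lens input of the train with the positive exit of $F(e_n)$, and its output with the negative entry of $J(e_1)$. No port is used twice.

Give the new edges the setting zero, and consider a ray that leaves the initial gate of $e_p$ towards $F(e_p)$ in state $(0,g_i)$. Its position is positive from then on, so it passes $F(e_p)$, $J'(e_{p+1})$, a gate, $F(e_{p+1})$, and so on. It enters the lens at time $t=3(n-p)+1$ in state $(tg_i,g_i)$ and leaves it in state $(-(3p-2)g_i,g_i)$. Its position is now negative, so it passes $J(e_1)$, a gate, $F'(e_1)$, $J(e_2)$, and so on. At time $\Lambda'$ it reaches the entry at which $e_p$ ended, in state $(0,g_i)$.

Multiply the slopes and the setting of the given lens by a large number $K$. Among the edges issuing from the positive exits of the forks $F(e)$, our ray uses exactly those of $F(e_p),\dots,F(e_n)$. Working down from $p=n$, we can add vectors to these edges so that, for every $p$, their total effect on this ray is the vector $(a_{e_p},b_{e_p})$ of the router. For large $K$, every run of the router now gives a run of the modified network, whose state at the corresponding gates is increased by $(0,Kg_i)$. Indeed, at these passages the position is the one in the router, and at all other passages its sign is decided by the term proportional to $K$.

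\emph{Inputs and outputs.} Give each router $m$ inputs by a complete binary tree of joins, with $t_0-1$ edges on each path, feeding the negative entry of the join in front of its first gate. On the $i$-th input edge add the vector that travels freely to $(0,Kg_i)$ at time $t_0$. Before that time the added vectors have distinct positions, in a fixed order, so suitable thresholds exist for large $K$. In the same way a tree of forks, behind the positive exit of the fork after the last gate, sends the rays to $m$ outputs according to $i$. On the output edges we subtract the added vectors.

The result is a lens of depth $d$ and duration $\Theta\le2\log_2M\,(\Lambda+3n)$. A router has fewer than $2M$ gates and $3M$ inner edges. It therefore accounts for at most $10M+6M+3mZ+4m\le m(3Z+20n)$ edges.
\end{proof}

\begin{theorem}\label{lens}
For every integer $r\ge1$ there are $n\ge2$ and a lens of depth $0$ with $n^r$ slopes, duration $\Lambda\le n^2$ and cost $Z=n^2$. It can be chosen with $a_e=b_e$ on all edges, with $b_e=0$ on input edges, and with no edge from an input to an output.
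\end{theorem}

\begin{proof}
Start from a single edge and apply Lemma \ref{step} $r$ times, the last time with $d=0$. The duration and the cost are $O_r(n\log^rn)$. Multiply lengths and positions by $3$. Then divide each edge into three unit edges with settings $(0,0)$, $(b',b')$, $(b'',b'')$, where $b'+b''=b_e$ and $2b'+b''=3a_e$. This does not change the edge maps. Finally take $n$ large.
\end{proof}

We now repeat this lens at $k$ scales. Label its edges injectively by pairs $(w,z)\in\{1,\dots,W\}\times\{1,\dots,Z\}$, so that the $w$-th input and output edges are $(w,1)$ and $(w,Z)$. Fix $\rho>0$. A ray carries a \emph{configuration} $(w;z_1,\dots,z_k)$, equal to $(1;1,\dots,1)$ at time $0$. It travels freely, except that the following rule is applied at times $1,2,\dots$.
\begin{quote}
If all $z_i=Z$, stop. Otherwise let $i$ be least with $z_i\ne Z$. The node at the end of the edge $(w,z_i)$ selects a next edge $e'=(w',z')$, using the sign of the position if it is a gate. Add $\rho^ib_{e'}$ to the slope and change the configuration to $(w';1,\dots,1,z',z_{i+1},\dots,z_k)$.
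\end{quote}

\begin{lemma}\label{selfsim}
There is $\rho_0>0$ such that the following holds for all $\rho<\rho_0$ and all $k$. The numbers $\sum_{i=1}^k\rho^if_i$, with $f_i\in F$, are distinct. A ray that starts at position $0$ with one of these slopes follows the rule until time $\Lambda^k$, when it stops at position $0$.
\end{lemma}

\begin{proof}
The first claim is clear for small $\rho$. We show by induction on time that the state is
$$\sum_{i=1}^k\rho^i(\Lambda^{i-1}x_i,u_i),$$
where the component $(x_i,u_i)$ performs successive runs of the lens starting from $(0,f_i)$, and spends time $\Lambda^{i-1}$ on each edge. The second label of its current edge is $z_i$. When it enters an edge with first label $w$, component $i-1$ starts a run from input $w$.

Consider a time less than $\Lambda^k$ that is divisible by $\Lambda^{i-1}$ but not by $\Lambda^i$. The components $j<i$ have just completed their runs, so $x_j=0$ and $z_j=Z$. Each has left by the output with the number of its input, so component $i$ is at the end of the edge $(w,z_i)$, and $z_i\ne Z$. The position is $\Lambda^{i-1}\rho^i(x_i+O(\Lambda\rho))$, with a constant that depends only on the lens. At a gate $x_i$ takes one of finitely many nonzero values. For small $\rho$ the rule therefore advances component $i$ correctly and restarts the lower ones. At time $\Lambda^k$ all components complete their runs.
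\end{proof}

\section{Iteration in a fixed network}\label{fixed}

The rule above uses a memory that grows with $k$. In this section we store this memory in the slope of the ray, so that a single network serves for infinitely many $k$. We begin with a network that refocuses and rescales an arithmetic progression of slopes.

\begin{lemma}\label{loops}
There is a network of forks and joins, with one input and one output, with the following property. For every $B\ge1$ there is $C\ge1$ such that, if $S\ge1$, $\alpha,\alpha'\in[1/2,B]$, $|\xi|,|\xi'|\le B$ and $n\ge CS^2$ is an integer, then some setting has runs of duration $\tau=6n+7$
$$\text{from }(\xi c,\ \alpha c+\sigma)\quad\text{to }(\xi'c+\tau\sigma,\ \alpha'c+\sigma)$$
for all integers $0\le c\le S$ and all $|\sigma|\le\min(\alpha,\alpha')/20$. The setting depends continuously on $\alpha,\alpha',\xi,\xi'$.
\end{lemma}

\begin{proof}
A \emph{loop} consists of a join, an edge to a fork, and a return edge from the fork to the join. Put three loops in series, so that the direct path has seven edges. Let $(\kappa_1,\kappa_2,\kappa_3)=(1,-2,1)$ and
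$$\alpha_i=\alpha+\tfrac i3(\alpha'-\alpha),\qquad
b_i=\frac{\alpha_i-\alpha_{i-1}}{\kappa_i},\qquad
a_i=-\frac{2n\alpha_i}{\kappa_i}.$$
Give the $i$-th return edge the vector $(a_i+b_i,b_i)$. After $j$ turns, a state $(x,u)$ at the join becomes $(x+j(2u+a_i)+j^2b_i,\ u+jb_i)$. For $u=\alpha_{i-1}c+\sigma$ and $j=n+\kappa_ic$ this equals
$$\big(x+2j\sigma+\kappa_i(\alpha_{i-1}+\alpha_i)c^2,\ \alpha_ic+\sigma\big)$$
plus a vector independent of $c$ and $\sigma$. We cancel such vectors on the edge that leaves the loop.

Suppose the ray makes $n+\kappa_ic$ turns in the $i$-th loop. Since $\sum\kappa_i=0$ and $\sum\kappa_i(\alpha_{i-1}+\alpha_i)=0$, the duration is $\tau$ and the final state is $(\xi''c+\tau\sigma,\alpha'c+\sigma)$ with $\xi''=O_B(1)$. Adding $\xi'-\xi''$ to $a_3$ gives the required state.

It remains to enforce these numbers of turns. Let $\alpha_*=\min(\alpha,\alpha')$. The $j$-th turn changes the position, both at the join and at the fork, by
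$$-\frac2{\kappa_i}\big((n-j)\alpha_i+j\alpha_{i-1}\big)+O_B(S).$$
For large $C$ this has the sign of $-\kappa_i$ and size at least $0.95\,n\alpha_*$. At the first visit to the join, and at the last visit to the fork, the position differs from a number independent of $c,\sigma$ by at most $\tau\alpha_*/20+O_B(S^2)<0.4\,n\alpha_*$. Thresholds at distance $n\alpha_*/2$ from these two numbers separate these visits from all the others.
\end{proof}

Fix an integer $D$. We represent a word $\sigma_1\dots\sigma_l$ of base $D$ digits by the state $(0,c)$, where $c=\sum_j\sigma_jD^{l-j}$. Let $f$ be an injective partial map on pairs $(q,\text{word})$ that preserves the length of words, where the \emph{mode} $q$ lies in a finite set. We call $f$ \emph{feasible} if there is one network, whose gates are forks and joins and whose inputs and outputs are indexed by modes, that has for each $l$ a setting realizing $f$ on words of length $l$ by runs of a common duration $O(lD^{2l})$. Compositions and inverses of feasible maps are feasible.

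Given an alphabet $\cA=\{0,\dots,|\cA|-1\}$ and a set of modes $Q$, a \emph{pass} applies a partial map $Q\times\cA\to Q\times\cA$ to the letters of a word from left to right, carrying the mode along.

\begin{lemma}\label{passes}
Suppose that each of $f$ and $f^{-1}$ can be computed by two passes over $\cA$ with modes in $Q$, together with changes of mode before, between and after them. If $D\ge100|\cA|^4|Q|^2$, then $f$ is feasible.
\end{lemma}

\begin{proof}
We use an enlarged alphabet. Its letters have four tracks: two hold letters of $\cA$, and two are blank or hold an element of $Q\times\cA$. There is also an end marker $\#$. These are at most $D/20$ letters, and we number them from $0$ on, extending the numbering of $\cA$. Below, Lemma \ref{loops} is used with $S=D^{l+1}$ and $B=D^2$. Trees of forks are padded with plain nodes so that all their paths have the same length $t\le D$.

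We can remove the last letter $\sigma$ of a word of length $l+1$ and leave by an output indexed by $\sigma$. Write $c=Dc'+\sigma$. Lemma \ref{loops} with $\alpha=\alpha'=D$ takes $(0,c)$ to $(\tau\sigma,c)$. As $\tau>Dc$, a tree of forks separates the values of $\sigma$. On each branch we subtract the contribution of $\sigma$ and obtain $(tDc',Dc')$. Lemma \ref{loops} takes this to $(0,c')$. Reversing this network, we can append a letter. We can also remove the first letter. Free motion gives positions proportional to $c$, so a tree of forks separates the leading digits, and we subtract and refocus as before. Each of these networks has a common duration $O(D^{2l})$.

Next consider a pass given by an \emph{injective} map $(q,\sigma)\mapsto(q',\sigma')$. For each $q$ take a network that appends a letter, followed by one that removes the first letter. Connect output $\sigma$ of the $q$-th network to input $\sigma'$ of the $q'$-th. By injectivity no input is used twice. Use the inputs and outputs indexed by $\#$ as the external ones. A ray then makes exactly $l+1$ rounds and performs the pass. So injective passes are feasible.

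The general case follows by Bennett's method \cite{Be}. A pass becomes injective if it records the old mode and letter on its own blank track. A change of mode becomes injective if the old mode is kept in an extra component of the mode. Compute $f$ in this way, copy the resulting word to the second track and the resulting mode to an extra component, and undo the computation. This realizes $v\mapsto(v,f(v))$. Exchange the two entries and apply the inverse of the same procedure for $f^{-1}$. Only $f(v)$ remains.
\end{proof}

\begin{theorem}\label{network}
For every $A>0$ there are a network $G$ and an edge $e_0$, starting at a gate, with the following property. For arbitrarily large $T$, some setting of $G$ has at least $T^A$ runs of duration $T$ that start along $e_0$ at position $0$ and follow pairwise different paths.
\end{theorem}

\begin{proof}
Take the lens of Theorem \ref{lens} with $r\ge47A$. Fix a large integer $K$, and put $D=Z^{11K}$ and $\rho=1/D<\rho_0$. Let $k=Kl$, where $l$ will tend to infinity. Write each index as $i=\kappa l+j$ with $0\le\kappa<K$ and $1\le j\le l$. We encode a configuration by the mode $w$ and the word whose $j$-th letter is $\sum_\kappa z_{\kappa l+j}(Z+1)^\kappa$. Consider three maps.
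\begin{itemize}
\item $f_1$ finds the least $i=\kappa l+j$ with $z_i\ne Z$ and passes to the mode $(\kappa,e)$, where $e=(w,z_i)$. It replaces $z_1,\dots,z_{i-1}$ by $1$ and $z_i$ by $0$. If there is no such $i$, it passes to the mode $(\mathrm{stop},w)$.
\item $f_2$, in the mode $(\kappa,e')$ with $e'=(w',z')$, replaces the entry $0$ by $z'$. It does nothing in a further mode, called start, in which all $z_i=1$.
\item $f_3$ changes the mode $(\kappa,(w',z'))$ to $w'$, and the mode start to $1$.
\end{itemize}
Here $e'$ is never an input edge, so $z'$ is the first entry different from $1$. Hence the three maps are injective. They and their inverses are computed by two passes with $O(K)$ modes: the first finds $\kappa$ and the second rewrites the word. For large $K$ we have $|\cA|\le Z^{2K}$ and $|Q|\le Z^K$, so they are feasible by Lemma \ref{passes}.

For each $\kappa$ take a copy of each gate and each plain node of the lens. Attach the output $(\kappa,e)$ of $f_1$ where $e$ ends. From the port where $e'$ starts, pass through a network of Lemma \ref{loops}, through $f_2$ in the mode $(\kappa,e')$, through another network of Lemma \ref{loops}, and then through $f_3$ and $f_1$. The line for the mode start is built in the same way, and its first edge $e_0$ issues from one additional gate. This is the network $G$. It does not depend on $l$. Every round, from one copied node to the next, has the same duration $\theta=O(lD^{2l})$.

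Let the two networks around $f_2$ end at times $t_1$ and $t_2$ of a round. In both take $\alpha=1$ and $\xi=0$. Take $(\xi',\alpha')=(-\gamma t_1,1-\gamma)$ in the first and $(\xi',\alpha')=(\gamma t_2,1+\gamma)$ in the second. Suppose $f_2$ changes $c$ to $c'$. By linearity, the effect of $\gamma$ is the same as that of adding $\gamma(c'-c)$ to the slope at the beginning of the round. In the mode $(\kappa,e')$ we have $c'-c=z'(Z+1)^\kappa D^{l-j}$. We choose
$$\gamma=\frac{\epsilon\,b_{e'}}{z'(Z+1)^\kappa D^{(\kappa+1)l}},
\qquad\text{so that}\qquad \gamma(c'-c)=\epsilon\rho^ib_{e'} .$$
Note that $\gamma$ does not depend on $j$. In the mode start we take $\gamma=0$.

Let $c_0$ encode the initial word, and start from $(0,c_0+\epsilon u_0)$, where $u_0$ is one of the slopes in Lemma \ref{selfsim}. For small $\epsilon>0$ the terms in $\epsilon$ affect no sign inside a round. After each round the state is therefore $(0,c)+\epsilon(\theta x,u)$, where $(x,u)$ is the state in Lemma \ref{selfsim}. So the copied gates make the choices prescribed by the rule.

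We obtain $n^{rk}$ runs of duration $T=\Lambda^k\theta$, all of which start and end at position $0$. Their initial slopes are distinct, so by linearity their paths are distinct. Finally $T=O(l\,n^{2k}n^{44k})$, so $T\le n^{47k}$ for large $l$.
\end{proof}

\section{Renormalization of unfoldings}\label{renorm}

In this section we show that a small family of rational polygons, after a linear change of coordinates, approximates a linear family through an almost arbitrary translation surface. We refer to \cite{Yo} for background.

The \emph{double} of a polygon is the flat sphere obtained by gluing two copies of it along the boundary. Suppose the angles are $\pi p_v/q$, $1\le v\le N$, where $q\ge5$ is prime and $p_v\ne q$. The \emph{unfolding} is the cyclic cover of degree $q$ of the double on which the holonomy becomes trivial. It is a translation surface of genus $g=(N-2)(q-1)/2$ in the stratum $\cH=\cH(p_1-1,\dots,p_N-1)$. Its set $\Sigma$ of zeros has one point over each vertex. As usual we pass to a finite cover of $\cH$ to remove orbifold points.

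Keep the directions of the sides fixed, one of them horizontal, and describe the lines of the sides by their signed distances $h\in\R^N$ from the origin. Write $(X_h,\omega_h)$ for the unfolding. The class $\omega_h\in H^1(X,\Sigma;\C)$ is linear in $h$, and a generator of the deck group multiplies it by $\zeta=e^{2\pi i/q}$. We have $H^1(X;\C)=\bigoplus_{a\ne0}H_a$, where $H_a$ is the eigenspace for $\zeta^a$. These spaces are Galois conjugate and have dimension $N-2$. The difference of two lifts of a side is a cycle whose period is a nonzero constant times the length of that side. The side lengths span $N-2$ linear forms in $h$. Hence the classes $\omega_h$ span $H_1$ over $\C$.

We use the following results. Here $\pi_*$ is the projection from relative to absolute cohomology, $a_t=\operatorname{diag}(e^t,e^{-t})$, and $u_s(x,y)=(x+sy,y)$.
\begin{enumerate}
\item[(R1)] Every $\GL$-orbit closure $\cM$ is an immersed submanifold given in period coordinates by real linear equations, and there are countably many of them. If $X$ has area one and a dense orbit in a connected stratum, the averages of $\delta_{a_tu_sX}$ over $0\le t\le T$, $0\le s\le1$ converge to the Masur--Veech probability measure \cite{EMM}.
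\item[(R2)] The Galois conjugates of $\pi_*T\cM$ are flat subbundles that respect the Hodge decomposition. Distinct conjugates intersect trivially and are orthogonal for the intersection form \cite{Wr,Fi}.
\item[(R3)] If $\pi_*T\cM=H^1$, then $\cM$ is a component of a stratum or consists of hyperelliptic surfaces \cite{MW}. A stratum with at least three zeros, one of them of odd order, is connected \cite{KZ}.
\item[(R4)] Over a connected stratum, the Lyapunov exponents of $a_t$ on $H^1$ are $\pm\lambda_i$ with $1=\lambda_1>\dots>\lambda_g>0$ \cite{AV}. The algebraic hull of the $\SL$-cocycle on $H^1$ is $\SL\times\mathrm{Sp}(H')$, where $H'$ is the symplectic complement of the span of $\Re\omega$ and $\Im\omega$ \cite{EFW}.
\item[(R5)] Let $\SL$ act on a vector bundle over an ergodic probability preserving action. Suppose the cocycle is log-integrable and there is no nontrivial measurable invariant subbundle. Then every lift of the measure to the projectivized bundle that is invariant under all $a_t$ and $u_s$ is carried by the top Oseledets subspace \cite{BEW}.
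\end{enumerate}

\begin{lemma}\label{dense}
There is a dense set of polygons in $\cP_N$ as above with the following properties. The $p_v$ are distinct and greater than $3$, and $p_v\equiv v\pmod2$ for $v<N$. No two adjacent angles add up to a multiple of $\pi$. The stratum $\cH$ is connected and the unfolding has a dense $\GL$-orbit in it.
\end{lemma}

\begin{proof}
Start from a polygon whose angles are distinct, with no angle and no sum of two adjacent angles in $\pi\Z$. Fix a small $\epsilon>0$ and a large prime $q$. The subgroup generated by $(1/q,2j/q)$ is $\epsilon$-dense in $\R^2/\Z^2$ unless it is annihilated by a nonzero character of size $O_\epsilon(1)$. This excludes $O_\epsilon(1)$ residues $j$. We can therefore choose a residue $j$ that is not excluded and for which $(1+j)/(1-j)$ is a primitive root modulo $q$.

For $v<N$ choose $p_v$ of the required parity, with $\pi p_v/q$ within $O(\epsilon)$ of the given angle, such that $jp_v\equiv t_v\pmod q$ with $|t_v|\le\epsilon q$. Define $p_N$ and $t_N$ by $\sum p_v=(N-2)q$ and $\sum t_v=0$. Then $jp_N\equiv t_N$, and $|t_v|<p_v$ for all $v$ if $\epsilon$ is small.

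Let $h$ range over a small open set of nearby polygons with these angles. By (R1) and Baire's theorem, some orbit closure $\cM$ contains $X_h$ for an open set of $h$. Choose $\cM$ of least dimension. It is then the orbit closure of $X_h$ for generic $h$ in that open set. By linearity $\pi_*T\cM\supset H_1$, so each $H_a$ lies in exactly one Galois conjugate of $\pi_*T\cM$.

By the Schwarz--Christoffel formula, $\omega$ is a constant multiple of $\prod(z-z_v)^{p_v/q-1}dz$. The function $y=\prod(z-z_v)^{t_v/q}$ is meromorphic on $X_h$. It has order $t_v$ at the $v$-th zero of $\omega$ and no other zeros or poles. So $\alpha=y\omega\in H_{1+j}$ and $\beta=\omega/y\in H_{1-j}$ are holomorphic. By the Ahlfors--Rauch formula, the derivative of the Hodge decomposition along $a_t$ pairs $\alpha$ with $\beta$ to a nonzero multiple of
$$\int\alpha\beta\,\frac{\bar\omega}{\omega}=\int|\omega|^2\ne0 .$$
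By (R2), $H_{1+j}$ and $H_{1-j}$ lie in the same conjugate. This criterion comes from \cite{MW}. Applying the Galois group and using the choice of $j$, we see that all the $H_a$ lie in the same conjugate. Thus $\pi_*T\cM=H^1$.

A hyperelliptic involution would fix every zero, since the orders are distinct. All orders would then be even, but $p_2-1$ is odd. By (R3), $\cM=\cH$.
\end{proof}

Fix such a polygon, with parameter $h$, and let $N$ be large. Area is a quadratic form on $\R^N$. The coordinate vectors of non-adjacent sides are orthogonal for it. The coefficient of a side with end angles $\psi,\psi'$ is $(\cot\psi+\cot\psi')/2\ne0$. So the form is definite on a subspace of dimension at least $N/4-1$. Let $V_0$ consist of the vectors $\eta$ in this subspace with $\int\omega_\eta\wedge\bar\omega_h=0$, and put
\begin{equation}\label{V}
V=\{\omega_\eta:\eta\in V_0\},\qquad d=\dim V\ge N/4-3 .
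\end{equation}
Since $\zeta^2\ne1$ we also have $\int\omega_\eta\wedge\omega_h=0$. Hence the real and imaginary parts of the elements of $V$ lie in $\widehat H=\pi_*^{-1}H'$.

\begin{theorem}\label{limit}
Let $B_1+iB_2$ be a small box in the period coordinates of $\cH$. For almost every $x\in B_1$ and every surface $Y\in x+iB_2$ there are a $d$-dimensional subspace $V_\infty\subset H^1(Y,\Sigma;\R)$, on which $\pi_*$ is injective, and elements $g_n\in\GL$ such that
$$g_nX_h\to Y,\qquad g_nV\to iV_\infty .$$
\end{theorem}

\begin{proof}
Let $\mathcal Z$ be the orbit closure of $(X_h,V)$ in the bundle of real $d$-planes in $H^1(Y,\Sigma;\C)=\R^2\otimes H^1(Y,\Sigma;\R)$. It is invariant under scaling, so we may normalize areas when convenient. We use the norm $\|v\|=\sup_\gamma|v(\gamma)|/|\gamma|$, where $\gamma$ runs over saddle connections, and the norms that it induces on tensor products and quotients. These are continuous, see \cite[\S5]{AG}, and bounded elements of $\SL$ distort them by uniformly bounded factors.

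Let $\xi\in\bigwedge^d(\R^2\otimes\widehat H)$ represent $V$. Let $\xi'$ be its image in the quotient bundle $\operatorname{Sym}^d\R^2\otimes\bigwedge_0^dH'$, where $\bigwedge_0^d$ denotes the primitive part. We claim that $\xi'\ne0$. The map $\eta\mapsto\pi_*\Re\omega_\eta$ is injective on $V_0$, because area is definite there. Its image is isotropic, because it is fixed by the reflection in the horizontal side, which reverses orientation. So the wedge product of a basis of this image is a nonzero primitive vector, and this vector is a component of $\xi'$.

Average the pair of lines $([\xi],[\xi'])$ under $a_tu_s$ as in (R1), and take a limit along a sequence $T\to\infty$. We obtain a probability measure $\hat\nu$ that is invariant under all $a_t$ and $u_s$ and lifts the Masur--Veech measure. The function $\phi([\xi])=\log(\|a_1\xi\|/\|\xi\|)$ is bounded and continuous, so along this sequence
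$$\int\phi\,d\hat\nu=\lim\frac1T\int_0^1\log\|a_Tu_s\xi\|\,ds .$$
The same holds for $\xi'$. By (R4) the quotient bundle has no nontrivial measurable invariant subbundle. By (R5) the limit for $\xi'$ is therefore its top exponent, $d+\lambda_2+\dots+\lambda_{d+1}$. The limit for $\xi$ is at least as large, because passing to a quotient does not increase norms.

The exponents on $\ker\pi_*$ vanish. So $d+\lambda_2+\dots+\lambda_{d+1}$ is also the top exponent of $\bigwedge^d(\R^2\otimes\widehat H)$, and it is simple. An $a_t$-invariant measure on a projectivized bundle is carried by the Oseledets subspaces. It follows that $[\xi]$ is $\hat\nu$-almost surely the top Oseledets line. In other words, $(Y,V^+(Y))\in\mathcal Z$ for almost every $Y$, where $V^+(Y)\subset H^1(Y,\Sigma;\R)$ is the sum of the Oseledets spaces for $\lambda_2,\dots,\lambda_{d+1}$.

The space $U(Y)=\R\Im\omega\oplus V^+(Y)$ consists of the classes that decay with exponent at least $\lambda_{d+1}$ along the backward orbit of $Y$. In particular it meets $\ker\pi_*$ trivially. Nearby surfaces with the same imaginary part have backward orbits that stay close, and their norms stay comparable \cite[\S5]{AG}. So in a small box, $U(Y)$ agrees almost everywhere with a function of $\Im\omega$ alone. Moreover $V^+(Y)$ is the hyperplane of $U(Y)$ that is symplectically orthogonal to $\Re\omega$, and this hyperplane depends continuously on $\Re\omega$. Since $\mathcal Z$ is closed, it contains the pair formed by $Y$ and this hyperplane for almost every imaginary part and \emph{every} real part in the box. A rotation by $\pi/2$ gives the statement.
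\end{proof}

\section{Networks on ring surfaces}\label{rings}

We have no control over the space $V_\infty$ in Theorem \ref{limit}. In this section we construct surfaces $Y$ near which a given network can be found, whatever $V_\infty$ is.

Let $G$ be a network with $E$ edges whose nodes are all gates. A \emph{copy} of $G$ on an oriented flat surface assigns to each gate five geodesic germs at a cone point. They represent exit $0$, entry $1$, exit $1$, entry $2$ and exit $2$, and each lies at angle $\pi$ counterclockwise from the previous one. To each edge $e$ the copy assigns a saddle connection $\sigma_e$ between the corresponding germs. Lengths are not prescribed. A geodesic that arrives close to entry $k$ continues close to exit $k$ if it passes to the right of the cone point, and close to exit $k-1$ if it passes to the left.

Consider a copy on the double of a polygon $P$. As $P$ varies, keep the first germ of each gate at a fixed angle to an adjacent side, and the others at successive angles $\pi$. Each $\sigma_e$ persists. Developing along it, we compare the frames of its two germs by a rigid motion. The copy is \emph{free} if the resulting map to $\mathrm{SE}(2)^E$ is a submersion at $P$.

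We now define the surfaces. Fix an integer $R$ and a small $\delta>0$. For $j\in\Z/R\Z$ take horizontal cylinders $C_j$ of circumference $2$ and $C_j',C_j''$ of circumference $1$. Divide the top of $C_{j-1}$ into two halves and glue them to the bottoms of $C_j'$ and $C_j''$. Glue the tops of $C_j'$ and $C_j''$ to the two halves of the bottom of $C_j$. We call $C_j'\cup C_j''$ a \emph{diamond}. The result, the \emph{ring}, has $2R$ simple zeros $z_1,\dots,z_{2R}$. Each boundary circle of $C_j$ has two \emph{junctions}, where the halves meet.

From each $z_i$ cut a slit of length less than $\delta$ to the right, along the boundary of the adjacent cylinder $C_j'$. The junction that has $C_j'$ on its left and $C_j''$ on its right is not next to the slit, and we call it \emph{clean}.

Let $N>4R$ and let the $p_v$ be as in Lemma \ref{dense}. Take a horizontally periodic surface $Y_i$ with two zeros, of orders $p_{2i-1}-3$ and $p_{2i}-2$, and with a horizontal saddle connection from the first to the second that is as long as the $i$-th slit. The last surface $Y_{2R}$ is also given zeros of orders $p_v-1$ for $v>4R$. Such surfaces exist. The sums of the orders are even, breaking up a zero gives the saddle connection, and we can then approximate by a square-tiled surface, rotate and rescale. Cut $Y_i$ along the saddle connection and glue it crosswise to the slit. We obtain a horizontally periodic surface in $\cH$.

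A \emph{ring surface} is obtained from this one by a small change of the real periods and of the heights of the cylinders, such that
\begin{itemize}
\item no nonzero class in $H_1(Y,\Sigma;\Z)$ has real period zero;
\item the moduli $m_c=w_c/\ell_c$ of the horizontal cylinders are rationally independent.
\end{itemize}
Here $w_c$ and $\ell_c$ are the height and the circumference of the cylinder $c$. By the first condition, the vertical flow on each $Y_i$ has no saddle connection and is minimal. A vertical ray that hits a slit therefore follows a \emph{route} through $Y_i$ and comes back through the same slit.

We write $Y(t)$ for the surface obtained by shearing each cylinder $c$ so that its top moves by $t_c$. We call $t_c$ the \emph{twist} of $c$.

\begin{lemma}\label{transitive}
For every $\nu$ there are $R_0$ and $\delta_0$ such that the following holds if $R>R_0$ and $\delta<\delta_0$. Take an ordered set of at most $\nu$ distinct points on the bottom circle of $C_j$, and one of the same size on the top circle of $C_{j+R_0}$. Then $C_j,\dots,C_{j+R_0}$ and the diamonds between them can be twisted so that corresponding points are joined by vertical segments whose interiors miss the zeros and the slits.
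\end{lemma}

\begin{proof}
Twisting rotates the points in each cylinder by an amount of our choice. Call a set of points \emph{narrow} if it lies in an arc of length $1/10$.

We first make the set narrow. Suppose it is covered by at most $\nu$, and at least two, arcs of small length $\epsilon\ge\delta$. If two arcs are within $100\nu\epsilon$ of each other, we cover both by one arc. Otherwise, the rotations that put the centres of two given arcs into different halves have measure at least $100\nu\epsilon$. Those for which some arc meets a junction or the slit have measure at most $3\nu\epsilon$. So we can send whole arcs into both cylinders of the next diamond. In each of these cylinders we can bring one arc within $10\nu\epsilon$ of the next clean junction, again with all arcs avoiding the zero and the slit. In both cases the number of arcs drops, and their length can be taken to be $200\nu\epsilon$. We start with $\epsilon=\delta$. For small $\delta$ the set is narrow after at most $\nu$ diamonds. The same argument applies downwards to the target set.

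It remains to pass between two narrow sets. A narrow set can cross a diamond unchanged, through $C''$. One diamond can also change any one gap. To do so, place the clean junction in that gap, and put the two blocks at the required distance on the two sides of the next clean junction.

Three diamonds turn consecutive blocks $I_1,I_2,I_3$ into $I_1,I_3,I_2$, where $I_1$ may be empty. The first opens the gap between $I_2$ and $I_3$ to $1/2$. The second sends $I_1$ through $C'$ and $I_2,I_3$ through $C''$, which is rotated so that $I_3$ comes first, next to $I_1$. The third closes the gap between $I_3$ and $I_2$.

Thus we can shrink all gaps, produce any order, and then set the gaps to their target values. The number of diamonds used is bounded in terms of $\nu$.
\end{proof}

Let $\Sigma'$ be the set of the $4R$ endpoints of the slits, and put
$$\sH=H_1\big(Y\setminus(\Sigma\setminus\Sigma'),\ \Sigma';\ \R\big).$$
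A \emph{test} is a pair of surjective linear maps
$$\Pi=(\Pi_1,\Pi_2):\sH\to\R^{N-2}\times\R^{N-2},\qquad \beta:\sH\to\R^{N-4R-1}.$$
Classes $\sigma_1,\dots,\sigma_E\in\sH$ \emph{pass} the test if the $2E$ vectors $\Pi_1\sigma_e,\Pi_2\sigma_e$ are linearly independent, and so are the $E$ vectors $\beta\sigma_e$.

\begin{lemma}\label{draw}
There are $R$, $\delta$ and $N_0$, depending only on $E$, with the following property. Let $Y$ be a ring surface with $N\ge N_0$, let $(\Pi,\beta)$ be a test, and let $V_1\subset H^1(Y,\Sigma;\R)$ be a subspace of dimension at least $N/10$ on which $\pi_*$ is injective. Then some $Y(t)$ carries a vertical copy of $G$, with gates in $\Sigma'$, whose edges pass the test and are linearly independent as functionals on $V_1$.
\end{lemma}

\begin{proof}
Take $R_0$ and $\delta_0$ from Lemma \ref{transitive} with $\nu=5E$. Put $R_1=(2E+1)(R_0+1)$ and $R=(4E+1)R_1$, and let $\delta<\min(\delta_0,1/(100ER))$.

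\emph{Choice of routes.} Join the ends of a route through $Y_i$ to $z_i$ along the slit. This gives a class in $\sH$, and finitely many classes arise. The first return loops of a vertical flow without saddle connections span the homology of the punctured surface, see \cite{Yo}. So the route classes span $\sH$ modulo the classes of paths in the ring. Let $\sH_0$ be spanned by the latter, together with the classes of the vertical separatrices that run through $Y_i$ from the left end of the slit until they first return to it. The dimension of $\sH_0$ is bounded in terms of $R$.

The maps $\Pi$, $\beta$ and the evaluation map $\sH\to V_1^*$ are surjective. Divide their targets by the images of $\sH_0$. For $\Pi$, divide both factors by $\Pi_1\sH_0+\Pi_2\sH_0$. If $N_0$ is large, all the quotients have dimension at least $2E$.

Consider $E$ combinations $\sum_r\mu_{e,r}\,r$ of the route classes $r$. In the quotients, each of the three required independence conditions holds for some real $\mu$. So all three are implied by the non-vanishing of one nonzero polynomial in $\mu$ of degree $4E$, a product of three minors. A nonzero polynomial of degree $4E$ cannot vanish at all points with non-negative integer coordinates of sum at most $4E$. We can therefore assign to each edge a nonempty list of routes, at most $4E$ in total, such that the conditions hold whatever elements of $\sH_0$ are added to their sums. Routes come in open parallel families, so we may take the chosen ones to be distinct segments.

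\emph{Laps.} The chosen routes are attached to at most $4E$ diamonds. Hence there is a \emph{stretch} of $R_1$ consecutive cylinders $C_j$, with the diamonds between them, none of which is one of these. Twist the ring cylinders outside the stretch independently and uniformly at random. Prolong each chosen route vertically, backwards to the top of the stretch and forwards to its bottom. After each cylinder a prolongation is uniformly distributed on a boundary circle. So the probability that some prolongation meets a zero or a further slit is at most $4E\cdot2R\cdot2\delta<1$. Fix twists for which this does not happen. We obtain disjoint \emph{laps} from the top of the stretch to its bottom, each containing exactly one route.

\emph{Gates.} There are at most $2E$ gates. Assign them to diamonds of the stretch that are separated from each other, and from the ends, by at least $R_0$ diamonds. Each gate is placed at the lower zero $z_i$ of its diamond. Entry $1$ is the vertical germ arriving at the clean junction, and entry $2$ is the one arriving at the other junction. Exit $0$ goes up into $C'$ and exit $1$ into $C''$. Exit $2$ goes up into $Y_i$ from the left end of the slit, and later enters $C'$ through the slit. Consecutive germs make angle $\pi$, as required.

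The edge $e$ is to rise from its initial gate to the top of the stretch and then run through its laps in order. It crosses the whole stretch between consecutive laps, and at the end it rises from the bottom of the stretch to its terminal gate. At any level of the stretch there are at most $5E$ strands. Below the diamond of a gate, we prescribe that the strands ending there arrive at their junctions, and that the others arrive at distinct points off the junctions and the slit. We twist that diamond so that all strands leaving it avoid its upper zero and slit. Lemma \ref{transitive}, whose proof allows any larger number of diamonds, makes all the remaining connections.

The class of the resulting saddle connection $\sigma_e$ is the sum of its routes plus an element of $\sH_0$. This proves the lemma.
\end{proof}

The horocycle orbit of a ring surface is dense in its torus of twists, compare \cite{SW}. We use this to replace twisting by a small deformation within $V_\infty$. We write $Y+iy$ for the surface whose periods are those of $Y$ plus $iy$.

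\begin{theorem}\label{nearY}
Let $Y$ and $(\Pi,\beta)$ be as in Lemma \ref{draw}. Let $V_\infty\subset H^1(Y,\Sigma;\R)$ have dimension at least $N/5$, with $\pi_*$ injective on it. Then there are arbitrarily small $y\in V_\infty$ such that $Y+iy$ carries a copy of $G$ by parallel non-horizontal saddle connections, with gates in $\Sigma'$, whose edges pass the test and are linearly independent as functionals on $V_\infty$.
\end{theorem}

\begin{proof}
We write $c$ also for the core curve of the cylinder $c$, and $n_c(\sigma)$ for the signed number of upward crossings of $c$ by $\sigma$. For $y\in V_\infty$ define the class
$$\tilde y(\sigma)=\sum_cn_c(\sigma)\,m_c\,y(c).$$
Its absolute part is dual to the cycle $\sum m_cy(c)\,c$, on which $y$ takes the value $\sum m_cy(c)^2$. So $\pi_*\tilde y\ne0$ unless $y$ vanishes on all cores. Let $V_1$ be the kernel of $y\mapsto\tilde y$ if this has at least half the dimension of $V_\infty$, and the image otherwise. In both cases Lemma \ref{draw} applies. It gives twists $t$ and a vertical copy $(\sigma_e)$ on $Y(t)$.

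For an integer vector $k=(k_c)$ put $\sigma^k=\sigma-\sum_cn_c(\sigma)k_c\,c$. This is the action of a product of Dehn twists. Put $y^k(\sigma)=y(\sigma^k)$. Comparing periods, we see that after this change of marking
\begin{equation}\label{shear}
u_s(Y+iy)=Y(t')+(s+i)\,y^k,\qquad t'_c=sw_c-k_c\ell_c ,
\end{equation}
provided that $t'$ is close to $t$ and both perturbations are small.

By Kronecker's theorem there is a sequence of pairs $(s,k)$ with $s\to\infty$ and $t'\to t$. We can choose it so that the classes $\sigma_e^k$ pass the test. Indeed, passing is implied by $\Delta(k)\ne0$, for a polynomial $\Delta$ with $\Delta(0)\ne0$. Write $\Delta(sm-z)=\sum_js^j\Delta_j(z)$, where $m=(m_c)$, and let $\Delta_j$ be the highest nonzero coefficient. Choose $z$ arbitrarily close to $(t_c/\ell_c)$ with $\Delta_j(z)\ne0$. If $s\to\infty$ and $sm-k\to z$, then eventually $\Delta(k)\ne0$. A diagonal choice gives the sequence.

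Along this sequence there are linear maps $y_s:V_1\to V_\infty$ such that
$$y_s(v)\to0,\qquad (s+i)\,y_s(v)^k\to v .$$
If $V_1$ is the kernel, take $y_s(v)=v/s$. If it is the image, choose $y$ linearly in $v$ with $\tilde y=v$, and take $y_s(v)=-y/s^2$. This works because $k/s\to m$.

The real periods of the $\sigma_e$ on $Y(t')$ tend to zero, and the $\sigma_e$ are independent on $V_1$. So there are $v_s\to0$ in $V_1$ for which these real periods vanish on the surface \eqref{shear} with $y=y_s(v_s)$. This surface tends to $Y(t)$. For large $s$ the saddle connections therefore persist, are vertical, and form a copy of $G$. Apply $u_s^{-1}$. The resulting edges have the classes $\sigma_e^k$, and these are independent on $y_s(V_1)\subset V_\infty$.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{proofC}

In this section we combine Theorems \ref{limit} and \ref{nearY}.

Take $R,\delta,N_0$ from Lemma \ref{draw}, with $N_0\ge60$, and let $N\ge N_0$. Let $P$ be a polygon as in Lemma \ref{dense}, with parameter $h$. It suffices to find free copies of $G$ arbitrarily near $P$. The space $V$ in \eqref{V} has dimension at least $N/5$.

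In the construction of a ring surface we may first choose the real periods generically and then choose the heights. So Theorem \ref{limit} gives a ring surface $Y\in\cH$, a space $V_\infty$ and a sequence $g_n$ with $g_nX_h\to Y$ and $g_nV\to iV_\infty$. Fix a period chart at $Y$ with a norm, and a small $\epsilon>0$.

For each test, Theorem \ref{nearY} gives a copy of $G$ that passes it, on a surface $Y+iy$ with $\|y\|<\epsilon$. The tests that a given copy passes form a Zariski open set. The Zariski topology is Noetherian, so there are \emph{finitely many} of these copies such that every test is passed by one of them.

For each of these copies, the condition that its edges keep their common direction is a system of $E$ real linear equations in the periods. This system has rank $E$ on $iV_\infty$. Hence, for large $n$, each of the copies also exists on a surface $g_nX_h+g_n\omega_\eta$ with $\eta\in V_0$ and $\|g_n\omega_\eta\|<2\epsilon$.

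The area of the class $g_n\omega_\eta$ is $2q\det g_n$ times the area form at $\eta$, and $\det g_n$ has a positive limit. The area form is definite on $V_0$. So $|\eta|\le C\epsilon$, with $C$ independent of $\epsilon$ and of large $n$. In particular the segment from $h$ to $h+\eta$ consists of polygons near $P$. Following periods along this segment shows that the surface above is $g_nX_{h+\eta}$.

Fix such an $n$. It identifies $\sH$ with the corresponding homology group of the unfolding, where $\Sigma'$ lies over the vertices $1,\dots,4R$. We define a test.

Let $\Pi_1\sigma$ and $\Pi_2\sigma$ be the real and imaginary parts of the linear form $h'\mapsto\omega_{h'}(\sigma)$ on $\R^N$ modulo translations of the polygon. The image of absolute homology under this period map is invariant under multiplication by $\zeta$, so it is a complex subspace. It contains a nonzero multiple of each side length. Hence $\Pi$ is surjective.

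Let $\beta\sigma$ list the intersection numbers, in the double, of the projection of $\sigma$ with the $N-4R-1$ sides that join two of the vertices $4R+1,\dots,N$. Small loops around the zeros over these vertices show that $\beta$ is surjective.

One of our finitely many copies passes this test. Apply $g_n^{-1}$, which preserves orientation and angles equal to $\pi$, and project to the double of the polygon with parameter $h+\eta$. We obtain a copy of $G$ there, and we check that it is free.

Translating the sides does not change the rotation parts of the $E$ rigid motions. It changes their translation parts by the periods of the $\sigma_e$, up to fixed rotations. By the condition on $\Pi$ this derivative is on to $\R^{2E}$. Now rotate one of the sides used in $\beta$ by an angle $\varphi$. The rotation part for $\sigma_e$ is a product of reflections, and it changes by $\pm2\varphi$ times the corresponding entry of $\beta\sigma_e$, with a sign that does not depend on $e$. By the condition on $\beta$ this derivative is on to $\R^E$. So the map to $\mathrm{SE}(2)^E$ is a submersion. Since $\epsilon$ was arbitrary, the theorem follows.\qed

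\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{proofAB}

In this final section we first show that the runs of a network give rise to generalized diagonals, and then we apply Baire's theorem.

\begin{lemma}\label{paraxial}
Let $P$ carry a free copy of $G$, and give each edge the length of its saddle connection. Suppose some setting has $M$ runs of duration at most $T$ that start along the same edge at position $0$, any two of which separate at some gate. Then there are polygons $P'$ arbitrarily close to $P$ with $\cN_{P'}(T+1)\ge(M-1)/4$.
\end{lemma}

\begin{proof}
We describe the rigid motion of an edge by three coordinates $(L,a,b)$. In the frame of the terminal germ, the initial cone point has longitudinal coordinate $-L$. The line extending the initial germ makes angle $b$ with the axis and passes the terminal cone point with transverse coordinate $a$. Since the copy is free, for all small $\epsilon>0$ there is a polygon $P'$, tending to $P$ as $\epsilon\to0$, with coordinates $(L_e,\epsilon a_e,\epsilon b_e)$.

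Consider a line with transverse coordinate $\epsilon x$ and angle $\epsilon u$ in the initial frame of $e$. In the terminal frame it has transverse coordinate $\epsilon(x+L_eu+a_e)+O(\epsilon^2)$ and angle $\epsilon(u+b_e)$. There are finitely many runs and their sign conditions are strict. So for small $\epsilon$ each run is followed by a geodesic of the double that issues from the initial cone point and passes every gate on the prescribed side.

Take two of these geodesics with consecutive initial directions, and develop them along the common part of their paths. Each cone point passed before they separate lies on the same side of both. Hence all the rays between them follow the same edges. The cone point at which they separate lies between them, so one of these rays is a saddle connection of length at most $T+1$. We obtain $M-1$ distinct oriented saddle connections. At most four of them project to the same generalized diagonal.
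\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Take the network of Theorem \ref{network} for the exponent $A+1$. Suppress its plain nodes by concatenating edges, and regard its inputs and outputs as gates with one used port. Call the result $G$. Let $G'$ be obtained by inserting in each edge $e$ of $G$ a join followed by a fork, with a return edge from the negative exit of the fork to the positive entry of the join. Let $N\ge N_0$, where $N_0$ is given by Theorem \ref{thmC} for $G'$.

Let $P$ carry a free copy of $G'$. For an edge $e$ of $G$, let $\ell_e$ be the length of the direct path that replaces it and $\ell_e'$ the length of its loop. Choose a large $\lambda$. By freeness we can change the lengths of the return edges by $O(1/\lambda)$, keeping a free copy, so that
$$\ell_e+n_e\ell_e'=\lambda L_e$$
with positive integers $n_e$. The polygons obtained in this way are still dense. Fix one of them, and with it $\lambda$.

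Any finite set of runs of $G$ can now be reproduced in $G'$, with positions and durations multiplied by $\lambda$. To do this, put the vector $(B,0)$ on each return edge, where $B$ is large. Take the threshold $B/2$ at the join and $(n_e-\frac12)B$ at the fork. Each run then makes exactly $n_e$ turns. On the edge leaving the loop put the vector $(\lambda a_e-n_eB,\ b_e)$.

By Theorem \ref{network} and Lemma \ref{paraxial}, for arbitrarily large $T$ there are polygons $P'$, as close as we like to the fixed one, with
$$\cN_{P'}(\lambda T+1)\ge(T^{A+1}-1)/4 .$$
Here $\lambda$ does not depend on $T$. Therefore, for each $j$, the set
$$\mathcal U_j=\{P\in\cP_N:\ \cN_P(T)>jT^A\ \text{for some}\ T\ge j\}$$
is dense. It is also open, because finitely many generalized diagonals persist under small perturbations and their lengths vary continuously. The residual set $\bigcap_j\mathcal U_j$ has the required property.\qed

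\subsection{Proof of Theorem \ref{thmB}}
The two lower limits are bounded by \eqref{knt}, and the upper limit for $\cN_P$ by Theorem \ref{thmA}.

A generalized diagonal of length at most $T$, where $T\ge1$, makes at most $C_PT$ reflections. By unfolding, it is determined by its two endpoints and the sequence of sides that it hits. Since $\mathrm p_P$ is non-decreasing,
$$\cN_P(T)\le N^2(n+1)\,\mathrm p_P(n),\qquad n=\lceil C_PT\rceil .$$
Theorem \ref{thmA} with the exponent $A+1$ now gives the upper limit for $\mathrm p_P$. We intersect these residual sets.\qed

\end{document}
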